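\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}%
{\begin{trivlist}\item[\hspace*{\labelsep}{\it Proof.\/}]}%
{\hfill$\Box$\end{trivlist}}

\begin{document}

\title{\bf A New Upper Bound on Online Vector Bin Packing,\\
Tight up to an Additive Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Online vector bin packing is the basic model for placing jobs with $d$
resource demands on identical machines. The upper bound $d+0.7$ on its
asymptotic competitive ratio was proved for First Fit in 1976 and has
not been improved since. In this paper we give a deterministic
polynomial-time algorithm with ratio at most $d/2+10$, and we prove that
every deterministic algorithm has ratio at least $\lceil d/2\rceil$. This
determines the best deterministic ratio up to an additive constant, for
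all $d$. We also show that the best deterministic absolute ratio is
$d/2+O(\log d)$.

The proof of the upper bound resembles the way Han, Chin, Ting, Zhang and Zhang
analyzed the Super Harmonic algorithm for rectangle packing. They charge
a shared bin half to each of its two parts, and they bound a function of
two variables by a product. We charge one half to each of two vectors
that share a bin. When this exceeds half the volume of a vector, we make
up the difference by coloring a fraction of such vectors red and packing
them in threes. The remaining vectors are packed under a capacity that
grows with the volume in the bin, and a product bound controls the waste.
\end{abstract}

\section{Introduction}

In $d$-dimensional vector bin packing, an item is a nonzero vector
$x=(x_1,\dots,x_d)\in[0,1]^d$. A set of items fits in a bin if its sum is
at most 1 in every coordinate. The task is to distribute a list of items
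over as few bins as possible. We study the online problem, where each
item has to be assigned to its final bin before the next one is revealed.
All algorithms in our results are deterministic.

\paragraph{Asymptotic competitive ratio}
For a list $L$, write $A(L)$ for the number of bins that algorithm $A$
uses and $OPT(L)$ for the minimum number. The {\em asymptotic competitive
ratio} of $A$ is
\[
 R_A^\infty=\limsup_{k\to\infty}\ \sup\{A(L)/k \mid OPT(L)=k\}.
\]
The {\em absolute competitive ratio} is the supremum of $A(L)/OPT(L)$
over all nonempty lists. It is never smaller than $R_A^\infty$.

\paragraph{Previous work}
For $d=1$, First Fit has asymptotic ratio 1.7. It was beaten by Yao
\cite{Yao80} and then by a series of Harmonic-type algorithms
\cite{LL85,RBLL89,S02,BBDEL18}. The best ratio lies between 1.542
\cite{BBDEL21} and 1.579 \cite{BBDEL18}. Algorithms of this type also
work well for rectangles. Seiden and van Stee \cite{SS03} obtained the
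ratio 2.66013, and Han et al.~\cite{HCTZZ11} obtained 2.5545 with new
weighting functions for Super Harmonic.

For vectors there has been no such progress on the algorithmic side. Kou
and Markowsky \cite{KM77} proved an upper bound of $d+1$, and Garey,
Graham, Johnson and Yao \cite{GGJY76} showed that the ratio of First Fit
is $d+0.7$. Balogh, Cohen, Epstein and Levin \cite{BCEL21} list this as
the best known bound, and we know of no later improvement for any
$d\ge2$. Better ratios are known when all entries are small compared with
the bin \cite{ACKS13,ACFR16}; for very small entries the ratio approaches
$e$ \cite{ACFR16,ACR17}.

The early lower bounds were below 2 \cite{GKW94}. Balogh et
al.~\cite{BBDEL20} proved 2.037 for $d\ge2$. Azar, Cohen, Kamara and
Shepherd \cite{ACKS13} derived a bound of $\Omega(d/\log^2d)$ on the
absolute ratio from online graph coloring \cite{HS94}. For the asymptotic
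ratio, Bansal and Cohen \cite{BC20} proved $\Omega(d/\log^3d)$, also for
randomized algorithms, and Balogh et al.~\cite{BCEL21} proved
$\Omega(d/\log^2d)$. The latter paper also gives bounds for small
dimensions, such as $9/4$ for $d=3$ and $3$ for $d=14$. These results left
open whether First Fit is optimal, and what the best ratio is.

\paragraph{Our contributions}
We determine the best deterministic asymptotic ratio up to an additive
constant.
\begin{itemize}
\item We design an algorithm with asymptotic ratio at most $d/2+10$
(Theorem~\ref{th:upper}). It beats First Fit for every $d\ge19$, by a
factor that tends to 2. A variant has absolute ratio $d/2+O(\log d)$
(Theorem~\ref{th:absolute}).
\item We show that the coefficient $1/2$ is optimal: no algorithm has
asymptotic ratio below $\lceil d/2\rceil$ (Theorem~\ref{th:lower}).
\end{itemize}
The proofs are self-contained, but several ideas in them are borrowed.
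Reserving a fixed fraction of each item type for special bins goes back to
\cite{Yao80,LL85,RBLL89,S02}. Charging a shared bin by halves and bounding
by a product have counterparts in \cite{HCTZZ11}, which builds on \cite{SS03}. The lower
bound uses the bisection adversary of \cite{BCKK04,BBDEL20}. Its test,
whether an item opens a new bin, appears in \cite{BCEL21}. Encoding
conflicts by tiny entries of almost-unit vectors is as in \cite{ACKS13}.
The new ingredients are a red fraction proportional to the slack of an
item, a capacity that depends on the volume in the bin, and an offline
packing that combines different rounds of the adversary.

\paragraph{Organization of Paper}
Section 2 recalls First Fit and Super Harmonic. Section 3 presents the
algorithm and its weighting function, and Section 4 analyzes them.
Section 5 proves the lower bound. Section 6 lists what remains open.

\section{Preliminaries}

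The {\em volume} of a nonnegative vector $z$ is $|z|=\sum_j z_j$, and
$v(L)$ is the total volume of a list $L$. The {\em load} of a bin is the
sum of its items. Throughout Sections 2--4, $L$ is the whole input and
$N=OPT(L)$. For every coordinate $j$,
\begin{equation}\label{eq:basic}
 \sum_{x\in L}x_j\le N
 \qquad\text{and at most $N$ items have $x_j>1/2$.}
\end{equation}
In particular, $v(L)\le dN$.

\subsection{The First Fit algorithm}

First Fit puts each item into the earliest bin in which it fits, and opens
a new bin if there is none. Its weakness is that one full coordinate can
make a bin useless. Two copies of $(\frac12,0)$ form a bin of volume 1
that refuses $(\epsilon,\frac12)$ for every $\epsilon>0$.

Let {\em Pair Fit} be First Fit with at most two items per bin. The
following is the usual bound for a maximal matching.

\begin{lemma}\label{lem:pair}
On a sublist of $L$ with $n$ items, Pair Fit uses at most $n/2+N/2$ bins.
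\end{lemma}
\begin{proof}
Consider the items that are alone in their bins at the end. No two of them
fit together, since otherwise the later one would not have opened a bin.
So there are at most $N$ of them. Every other bin holds two items.
\end{proof}

\subsection{The Super Harmonic algorithm}

Super Harmonic \cite{S02} packs one-dimensional items. It divides them
into types, and it colors $\lfloor\alpha_i n\rfloor$ of the first $n$ items
of type $i$ red and the others blue. Here $\alpha_i$ is a constant. If blue
items are packed $\beta_i$ to a bin and red items $\gamma_i$ to a bin, then
a type-$i$ item has the natural weight
\begin{equation}\label{eq:SH}
 \frac{1-\alpha_i}{\beta_i}+\frac{\alpha_i}{\gamma_i}.
\end{equation}
This counts a bin twice if it contains both colors. Han et
al.~\cite{HCTZZ11} let each color pay for half of such a bin. They use one
extremal item to tell which bins can remain incomplete. For rectangles they
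then bound the weight by a product of two one-variable functions, which can
be summed one dimension at a time. Our analysis has similar steps, but we need none of
their theorems.

\section{A New Algorithm and Its Weighting Function}

\subsection{Intuitions for defining weights}

Since $v(L)\le dN$, it is enough to reach an average volume of 2 per bin,
apart from $O(N)$ bins. So an item $x$ should have weight about $|x|/2$.

By Lemma~\ref{lem:pair}, any item can be packed at the price $1/2$. This
is good enough when $|x|\ge1$. Now take an item with one entry $1-s$ and
little else. Its weight should be $(1-s)/2$. We color a fraction $\alpha$
of such items red and pack the red ones three to a bin. With $\alpha=3s$,
expression (\ref{eq:SH}) becomes
\[
 \frac{1-3s}{2}+\frac{3s}{3}=\frac{1-s}{2},
\]
as required. The same choice keeps the number of incomplete red bins
small. An item with small $s$ is hard to combine with others, but it is
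also rarely red.

For items without a large entry we must avoid the weakness of First Fit.
We allow a coordinate to become full only when the bin has volume at
least 2.

\subsection{The Super Fit algorithm}

\paragraph{Classification}
An item $x$ is
\begin{itemize}
\item {\em heavy} if $|x|\ge1$,
\item {\em sharp} if $|x|<1$ and $\max_jx_j>2/3$,
\item {\em flat} if $|x|<1$ and $\max_jx_j\le2/3$.
\end{itemize}
A sharp item has exactly one coordinate $c(x)$ with $x_{c(x)}>2/3$, called
its {\em peak}. Its {\em slack} is $s(x)=1-x_{c(x)}$. From $|x|<1$ we get
\begin{equation}\label{eq:tail}
 \sum_{j\ne c(x)}x_j<s(x)<\frac13 .
\end{equation}
By (\ref{eq:basic}), at most $N$ sharp items have the same peak.

\paragraph{Coloring red or blue}
Let $K=6d$. The {\em type} of a sharp item $x$ is the pair $(c(x),i)$,
where $i=\lfloor3Ks(x)\rfloor\in\{0,\dots,K-1\}$. Its red fraction is
$\alpha(x)=i/K$. This depends only on the type, and
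\begin{equation}\label{eq:alpha}
 3s(x)-\frac1K<\alpha(x)\le3s(x).
\end{equation}
The $n$-th item of a type with fraction $\alpha$ is red if
$\lfloor\alpha n\rfloor>\lfloor\alpha(n-1)\rfloor$, and blue otherwise.
Thus $\lfloor\alpha n\rfloor$ of the first $n$ items of the type are red.

\paragraph{Conflicts between red items}
Let $x$ and $y$ be red items with different peaks. We say that $x$
{\em blocks} $y$ if $x_{c(y)}>s(y)/2$. Two red items are {\em in conflict}
if they have the same peak or one of them blocks the other.

Any three or fewer red items without a conflict fit in a bin. At the peak
of one of them, say $y$, their sum is at most
$1-s(y)+2\cdot s(y)/2=1$. In any other coordinate each item is below $1/3$
by (\ref{eq:tail}).

\paragraph{Admissible loads}
A nonnegative vector $z$ is {\em admissible} if
\[
 z_j\le\min\Big\{1,\ \frac{6+|z|}{8}\Big\}\qquad\text{for all }j.
\]
The capacity on the right grows from $3/4$ at volume 0 to 1 at volume 2.
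A single flat item is admissible.

\medskip
The algorithm keeps three separate groups of bins. When the rule for an
item finds no suitable bin, the item opens a new bin in its group.

\medskip\noindent{\bf Super Fit ($SF$)}
\begin{enumerate}
\item Pack heavy items and blue items together by Pair Fit.
\item Put a red item into the earliest red bin that holds at most two
items, neither of which is in conflict with it.
\item Put a flat item $x$ into the earliest flat bin whose load $z$ is such
that $z+x$ is admissible.
\end{enumerate}
All bins are feasible, and the $n$-th item takes $O(nd)$ arithmetic
operations.

\subsection{The weighting function}

We define
\[
 W(x)=\left\{\begin{array}{ll}
 \dfrac12 & \text{if $x$ is heavy,}\\[3mm]
 \dfrac{1-\alpha(x)}{2}+\dfrac{\alpha(x)}{3} & \text{if $x$ is sharp,}\\[3mm]
 \dfrac{|x|}{2} & \text{if $x$ is flat.}
 \end{array}\right.
\]

\begin{lemma}\label{lem:binweight}
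If a set $X$ of items fits in a bin, then
$\sum_{x\in X}W(x)\le d/2+1/36$.
\end{lemma}
\begin{proof}
Heavy and flat items satisfy $W(x)\le|x|/2$. For a sharp item,
(\ref{eq:alpha}) gives
\[
 W(x)=\frac12-\frac{\alpha(x)}6\le\frac{1-s(x)}2+\frac1{6K}
 \le\frac{|x|}2+\frac1{36d}.
\]
The set $X$ has volume at most $d$ and contains at most $d$ sharp items.
\end{proof}

\section{Analysis of Super Fit}

We bound the flat bins and the red bins separately, and then add up.

\subsection{A product bound for the flat bins}

A bin of load $z$ costs $1-|z|/2$ more than half its volume. The next lemma
bounds this deficit for a bin that refuses an item. Each term of the bound
is a function of the item times one coordinate of the load.

\begin{lemma}\label{lem:product}
Let $z$ be admissible and let $x$ be flat. If $z+x$ is not admissible, then
\[
 1-\frac{|z|}2\ \le\ 6\sum_{j=1}^d\frac{x_j}{|x|}\,z_j .
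\]
\end{lemma}
\begin{proof}
Choose a coordinate $j$ with
\[
 z_j+x_j>\min\Big\{1,\ \frac{6+|z|+|x|}8\Big\},
\]
and put $p=x_j/|x|$. We show that $1-|z|/2\le6pz_j$. Since $x$ is flat, we
have $x_j\le p\le1$ and $x_j\le2/3$. Since $z$ is admissible,
\begin{equation}\label{eq:adm}
 8z_j\le6+|z|.
\end{equation}

Case 1: $|z|+|x|\ge2$. Then $z_j>1-x_j$. If $x_j\le1/3$, then $z_j>2/3$,
and (\ref{eq:adm}) gives
\[
 1-\frac{|z|}2\le4(1-z_j)<4x_j\le6pz_j .
\]
If $1/3<x_j\le2/3$, then
\[
 1-\frac{|z|}2\le\frac{|x|}2<\frac43\le6x_j(1-x_j)\le6pz_j .
\]

Case 2: $|z|+|x|<2$. Then $8z_j+8x_j>6+|z|+|x|$. Together with
(\ref{eq:adm}) this gives $p>1/8$. Together with $|z|\ge z_j$ it gives
\begin{equation}\label{eq:zj}
 7z_j>6-(8x_j-|x|).
\end{equation}
As $1-|z|/2\le1-z_j/2$, it suffices to prove $(6p+\frac12)z_j\ge1$.

Suppose first that $p\le2/3$. Then $8x_j-|x|=(8p-1)|x|<8p-1$, so
$z_j>1-8p/7$ by (\ref{eq:zj}). The function $(6p+\frac12)(1-8p/7)$ is
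concave and equals $15/14$ both at $p=1/8$ and at $p=2/3$. Hence it exceeds
1 between these points.

Suppose now that $p>2/3$. Then
$8x_j-|x|=(8-1/p)x_j\le\frac23(8-1/p)$, so $z_j>2(1+p)/(21p)$ by
(\ref{eq:zj}). Therefore
\[
 \Big(6p+\frac12\Big)z_j>\frac{4(1+p)}7+\frac{1+p}{21p}
 \ge\frac{20}{21}+\frac2{21}>1 .
\]
\end{proof}

\begin{lemma}\label{lem:flat}
Let $L_f$ be the list of flat items. The number of flat bins is at most
$v(L_f)/2+6N+1$.
\end{lemma}
\begin{proof}
Suppose that there are $q\ge1$ flat bins, and let $x$ be the item that
opened the last one. Let $z^1,\dots,z^{q-1}$ be the loads of the other flat
bins when $x$ arrived. These loads are admissible, and each of the bins
refused $x$. By Lemma~\ref{lem:product} and (\ref{eq:basic}),
\[
 q-1\le\sum_{i=1}^{q-1}\frac{|z^i|}2
 +6\sum_{j=1}^d\frac{x_j}{|x|}\sum_{i=1}^{q-1}z^i_j
 \le\frac{v(L_f)}2+6N .
\]
\end{proof}

\subsection{Bounding the red bins}

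\begin{lemma}\label{lem:triple}
Suppose that $n$ red items are packed by rule 2 of $SF$. Suppose also that
each of them blocks at most $a$ of the others, and that at most $b$ of them
have the same peak. Then they occupy at most
\[
 \frac n3+1.388\Big(a+\frac b2\Big)
\]
bins.
\end{lemma}
\begin{proof}
Put $\Delta=a+b/2$. Call a bin {\em incomplete} if it ends with fewer than
three items. Let $U$ be the number of incomplete bins, and let $U_2$ of
them hold two items. The incomplete bins hold $U+U_2$ items in all. We
count the conflicting pairs among these items in two ways.

There are at most $a(U+U_2)$ pairs in which one item blocks the other, and
at most $\frac{b-1}2(U+U_2)$ pairs with a common peak. This makes at most
$(\Delta-\frac12)(U+U_2)$ conflicting pairs.

Now let $G$ and $G'$ be incomplete bins, with $G$ opened first. Each item of
$G'$ skipped $G$ at a time when $G$ held at most two items. So it is in
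conflict with an item of $G$. Hence there is at least one conflicting pair
between $G$ and $G'$, and there are at least two if both bins hold two
items. It follows that
\[
 \binom U2+\binom{U_2}2\le\Big(\Delta-\frac12\Big)(U+U_2),
\]
which is the same as $(U-\Delta)^2+(U_2-\Delta)^2\le2\Delta^2$. By the
Cauchy--Schwarz inequality,
\[
 2U-U_2=\Delta+2(U-\Delta)-(U_2-\Delta)\le(1+\sqrt{10})\Delta .
\]
The number of bins is
\[
 \frac{n-U-U_2}3+U=\frac n3+\frac{2U-U_2}3 ,
\]
and $(1+\sqrt{10})/3<1.388$.
\end{proof}

\begin{lemma}\label{lem:block}
In a run of $SF$, each red item blocks at most $2N$ red items.
\end{lemma}
\begin{proof}
Fix a coordinate $j$ and a number $\tau\ge0$. If a type with peak $j$
contains an item of slack less than $\tau$, then its red fraction is less
than $3\tau$ by (\ref{eq:alpha}). All types with peak $j$ together contain
at most $N$ items. So at most $3\tau N$ red items have peak $j$ and slack
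less than $\tau$.

A red item $x$ blocks a red item $y$ with peak $j\ne c(x)$ exactly when
$s(y)<2x_j$. By (\ref{eq:tail}), the number of items that $x$ blocks is
therefore at most $\sum_{j\ne c(x)}6x_jN\le2N$.
\end{proof}

\subsection{The asymptotic competitive ratio}

\begin{theorem}\label{th:weight}
For any list $L$,
\[
 SF(L)\le\sum_{x\in L}W(x)+9.97\,OPT(L)+d^2+1 .
\]
\end{theorem}
\begin{proof}
Let $n_h$, $n_b$ and $n_r$ be the numbers of heavy, blue and red items. By
Lemma~\ref{lem:block}, we may apply Lemma~\ref{lem:triple} with $a=2N$ and
$b=N$. So there are at most $n_r/3+3.47N$ red bins. Adding the bounds of
Lemmas~\ref{lem:pair} and~\ref{lem:flat}, we get
\[
 SF(L)\le\frac{n_h}2+\frac{n_b}2+\frac{n_r}3+\frac{v(L_f)}2+9.97N+1 .
\]
The terms $n_h/2$ and $v(L_f)/2$ are the weights of the heavy and the flat
items. A type with $n$ items and fraction $\alpha$ contributes
\[
 \frac n2-\frac{\lfloor\alpha n\rfloor}6
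 \le n\Big(\frac{1-\alpha}2+\frac\alpha3\Big)+\frac16
\]
to $n_b/2+n_r/3$. There are $dK=6d^2$ types, so $n_b/2+n_r/3$ exceeds the
weight of the sharp items by at most $d^2$.
\end{proof}

\begin{theorem}\label{th:upper}
For every $d\ge1$ and any list $L$,
\[
 SF(L)\le\Big(\frac d2+10\Big)OPT(L)+d^2+1 .
\]
In particular, $R^\infty_{SF}\le d/2+10$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:binweight} to each bin of an optimal packing, and
substitute into Theorem~\ref{th:weight}. We have $9.97+1/36<10$.
\end{proof}

\subsection{The absolute competitive ratio}

The term $d^2$ comes from rounding down the number of red items in each
type. We can reduce it by using fewer types and rounding up.

Let $\Lambda=\lceil\log_2d\rceil$. For $0\le i<\Lambda$, a sharp item has
{\em scale} $i$ if $2^{-i-1}<3s(x)\le2^{-i}$. Algorithm $SF'$ differs from
$SF$ as follows.
\begin{itemize}
\item Sharp items with $3s(x)\le2^{-\Lambda}$ are always blue.
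\item The type of any other sharp item consists of its peak and its scale
$i$. Colors are assigned so that $\lceil2^{-i}n\rceil$ of the first $n$
items of this type are red.
\item Each scale has its own group of red bins, packed by rule 2.
\end{itemize}

\begin{theorem}\label{th:absolute}
For any list $L$,
\[
 SF'(L)\le\Big(\frac d2+17\Big)OPT(L)+5\lceil\log_2d\rceil+1 .
\]
In particular, the absolute competitive ratio of $SF'$ is at most
$d/2+O(\log d)$.
\end{theorem}
\begin{proof}
Charge $1/2$ to each heavy or blue item, $1/3$ to each red item, and
$|x|/2$ to each flat item $x$. A heavy item is charged at most half its
volume. A type of scale $i$ with $n$ items is charged at most
$n(\frac12-2^{-i}/6)$. This is at most half its volume, because each of its
items has $|x|\ge1-s(x)\ge1-2^{-i}/3$. A sharp item without a scale has
$s(x)\le1/(3d)$, so it is charged at most $|x|/2+1/(6d)$. There are at most
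$dN$ such items. The total charge is therefore at most $v(L)/2+N/6$.

In scale $i$, at most $b=2^{-i}N+1$ red items have the same peak. If $x$
blocks an item $y$ of this scale, then $x_{c(y)}>s(y)/2>2^{-i}/12$. If $x$
also has scale $i$, its entries outside the peak sum to less than
$2^{-i}/3$, so at most three of them exceed $2^{-i}/12$. Thus
Lemma~\ref{lem:triple} applies to this scale with $a=3b$. The number of its
red bins exceeds the charge of its red items by at most
$1.388\cdot\frac72b<5b$. Over all scales, the excess is at most
$10N+5\Lambda$.

With Lemmas~\ref{lem:pair} and~\ref{lem:flat}, we obtain
\[
 SF'(L)\le\frac{v(L)}2+\Big(\frac16+10+\frac12+6\Big)N+5\Lambda+1 ,
\]
and $v(L)\le dN$ completes the proof.
\end{proof}

\section{A Lower Bound of $\lceil d/2\rceil$}

The adversary plays $T$ rounds with $d$ items each. The $j$-th item of a
round is close to the $j$-th unit vector. Its other entries are tiny, and
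they are chosen so that the algorithm never gets three items into a bin.
The offline packing uses about one bin per round.

\subsection{The input}

Fix an online algorithm $A$ and a positive integer $T$. Let $M=2^{dT+2}$,
and for integers $\lambda\le M$ define
\[
 \epsilon(\lambda)=(2d)^{\lambda-M-1}.
\]
Then $\epsilon(\lambda)\le1/(2d)$ and
$\epsilon(\lambda)=2d\,\epsilon(\lambda-1)$.

We call an item a {\em leader} if $A$ puts it into a new bin, and a
{\em follower} otherwise. The adversary maintains an interval $[lo,hi]$,
which starts as $[0,M]$. Just before it releases an item $x$, it computes
$\mu(x)=(lo+hi)/2$. After $A$ has packed $x$, it sets $hi=\mu(x)$ if $x$ is
a leader, and $lo=\mu(x)$ if $x$ is a follower. There are $dT$ items, so
the interval always has length at least 4. Each $\mu(x)$ is an integer at
distance at least 2 from both ends of the current interval.

Let $h_t$ be the value of $hi$ at the start of round $t$. This round
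consists of the items $x^{t,1},\dots,x^{t,d}$, in this order, where
\begin{equation}\label{eq:item}
 x^{t,j}_k=\left\{\begin{array}{ll}
 1-\epsilon(h_t-1) & \text{if }k=j,\\[1mm]
 \epsilon(h_t) & \text{if $k<j$ and $x^{t,k}$ is a follower,}\\[1mm]
 \epsilon(\mu(x^{t,j})) & \text{otherwise.}
 \end{array}\right.
\end{equation}
We call $j$ the {\em index} of $x^{t,j}$, and we denote the whole list by
$L_T$. Since $hi$ never increases and $lo$ never decreases, the following
hold for every round $t$.
\begin{itemize}
\item[(P1)] If $y$ is a leader of an earlier round, then $\mu(y)\ge h_t$.
\item[(P2)] If $y$ is a follower of an earlier round, or any item of round
$t$, then $\mu(y)\le h_t-2$.
\end{itemize}

\subsection{The online cost and the offline cost}

\begin{lemma}\label{lem:online}
Every follower is put into a bin whose only item is a leader of the same
round. Consequently, $A(L_T)\ge\lceil d/2\rceil T$, and $h_{t+1}\le h_t-2$
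for $1\le t<T$.
\end{lemma}
\begin{proof}
Let $x=x^{t,j}$ be a follower, and let $y$ be the leader that opened its
bin. Suppose that $y$ belongs to a round $t'<t$. By (\ref{eq:item}), the
entry $y_j$ is larger than $1/2$, or equals $\epsilon(h_{t'})$, or equals
$\epsilon(\mu(y))$. We have $h_{t'}\ge h_t$, and $\mu(y)\ge h_t$ by (P1).
So $y_j\ge\epsilon(h_t)$ in all three cases. As $x_j=1-\epsilon(h_t-1)$,
this gives $x_j+y_j>1$, a contradiction. Hence $y$ belongs to round $t$.

Any other item that is in the bin when $x$ arrives came after $y$. It is
therefore a follower $x^{t,k}$ with $k<j$. But then $x_k=\epsilon(h_t)$ and
$x^{t,k}_k=1-\epsilon(h_t-1)$, and these entries sum to more than 1. This
proves the first statement.

It follows that each round has at least as many leaders as followers, and
so at least $\lceil d/2\rceil$ leaders. It also follows that $x^{t,1}$ is a
leader, whence $h_{t+1}\le\mu(x^{t,1})\le h_t-2$.
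\end{proof}

\begin{lemma}\label{lem:offline}
$T\le OPT(L_T)\le T+d\,2^d$.
\end{lemma}
\begin{proof}
No two of the $T$ items of index 1 fit together, which gives the first
inequality.

The {\em pattern} of a round is the set of indices of its followers. Fix a
pattern $F=\{k_1<\dots<k_q\}$, and let $t_1<\dots<t_n$ be the rounds that
have this pattern. For $a=-q,\dots,n-1$, let $G_a$ consist of
\[
 \text{the followers } x^{t_{a+1},k_1},\,x^{t_{a+2},k_2},\,\dots,\,
 x^{t_{a+q},k_q}\ \text{ and all leaders of round } t_{a+q+1}.
\]
Here we omit the items that refer to $t_i$ with $i\notin\{1,\dots,n\}$.
These $n+q$ sets partition the items of the $n$ rounds. If each set fits in
a bin, then summing over the at most $2^d$ patterns proves the lemma.

The items of $G_a$ have distinct indices, so there are at most $d$ of them.
Fix a coordinate $k$. If no item of $G_a$ has index $k$, the sum in this
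coordinate is at most $d\cdot1/(2d)<1$. Otherwise let $y=x^{t,k}$ be the
item of index $k$. We claim that every other item $z\in G_a$ satisfies
\begin{equation}\label{eq:claim}
 z_k\le\epsilon(h_t-2).
\end{equation}

Case 1: $z$ belongs to a later round $t'>t$. Then
$z_k\le\epsilon(h_{t'})$ by (\ref{eq:item}) and (P2), and
$h_{t'}\le h_t-2$ by Lemma~\ref{lem:online}.

Case 2: $z$ belongs to round $t$. Then $y$ and $z$ are both leaders, so
$k\notin F$. The third line of (\ref{eq:item}) gives
$z_k=\epsilon(\mu(z))$, and (P2) applies.

Case 3: $z$ belongs to an earlier round. Then $z$ is a follower. If $y$ is
a leader, then $k\notin F$. If $y$ is a follower, then $k$ is larger than
the index of $z$. The round of $z$ has pattern $F$, so in either case the
second line of (\ref{eq:item}) does not apply to $z_k$. Again
$z_k=\epsilon(\mu(z))$, and (P2) applies.

By (\ref{eq:claim}), the sum in coordinate $k$ is at most
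$1-\epsilon(h_t-1)+(d-1)\,\epsilon(h_t-2)\le1$.
\end{proof}

\begin{theorem}\label{th:lower}
For every $d\ge1$, every deterministic online algorithm $A$ for
$d$-dimensional vector bin packing has $R_A^\infty\ge\lceil d/2\rceil$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:online} and~\ref{lem:offline},
\[
 \frac{A(L_T)}{OPT(L_T)}\ge\Big\lceil\frac d2\Big\rceil\cdot
 \frac{T}{T+d\,2^d},
\]
and $OPT(L_T)$ tends to infinity with $T$.
\end{proof}

\noindent{\bf Remarks}:
Every item of $L_T$ has an entry larger than $1/2$. A list of such items
has at most $d\cdot OPT$ members, so Pair Fit uses at most
$\frac{d+1}2OPT$ bins on it by Lemma~\ref{lem:pair}. For odd $d$, the best
ratio on these lists is therefore exactly $(d+1)/2$.

\section{Concluding Remarks}

By Theorems~\ref{th:upper} and~\ref{th:lower}, the best asymptotic
competitive ratio of a deterministic algorithm lies between
$\lceil d/2\rceil$ and $d/2+10$. By Theorems~\ref{th:absolute}
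and~\ref{th:lower}, the best absolute ratio lies between
$\lceil d/2\rceil$ and $d/2+O(\log d)$.

We have not optimized the constant 10. For $2\le d\le18$ our upper bound
does not improve on $d+0.7$, and beating First Fit in these dimensions
remains open. Our adversary reacts to the decisions of the algorithm, so
Theorem~\ref{th:lower} does not cover randomized algorithms against an
oblivious adversary. We do not know whether randomization can bring the
coefficient of $d$ below $1/2$.

\end{document}
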